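\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Testability and the first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated, large, virtually RFRS group with vanishing first $\ell^2$-Betti number is not Benjamini--Schramm rigid, even with unbounded flexibility. Hence its defining relations are not testable, and it is not stable, flexibly stable or very flexibly stable in permutations. This applies to all finite-volume hyperbolic $3$-manifold groups, all non-trivial knot groups, all hyperbolic free-by-cyclic groups and, with probability tending to one, a random equation in two permutations.
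\end{abstract}

\section{Introduction}

Let $E$ be a finite set of group words, viewed as a system of equations in unknown permutations. Following Becker, Lubotzky and Mosheiff \cite{BLM1,BLM2}, $E$ is \emph{testable} if, for every $\eps>0$, a randomized algorithm can distinguish the solutions in $\Sym(n)$ from the tuples that are $\eps$-far from all solutions, while reading a number of entries that does not depend on $n$. Distances are taken in the normalized Hamming metric $d$. The program of \cite{BLM2} is to decide which systems are testable. For example, $\mathsf{XY=YX}$ is testable \cite{AP}. We shall see that
\[
\mathsf{YXY^{-1}XY=XYX^{-1}YX},
\]
the relation of the figure-eight knot group, is not, and that the same holds for almost every equation in two unknowns.

The answer depends only on the group $\Gamma$ presented by $E$, through the following notions.

\begin{definition}
An \emph{almost action} of $\Gamma$ is a sequence of maps $f_n\colon\Gamma\to\Sym(X_n)$, with $X_n$ finite and $|X_n|\to\infty$, such that $d(f_n(\gamma\gamma'),f_n(\gamma)f_n(\gamma'))\to0$ for all $\gamma,\gamma'\in\Gamma$.
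\begin{enumerate}
\item A \emph{correction} is a sequence of actions of $\Gamma$ on finite sets $Y_n\supseteq X_n$ such that, for every $\gamma$, we have $\gamma x=f_n(\gamma)x$ for all but $o(|X_n|)$ points $x\in X_n$. It is \emph{strict} if $Y_n=X_n$.
\item The almost action is \emph{locally genuine} if there are homomorphisms $f_n'\colon\Gamma\to\Sym(X_n)$ with the following property. For each finite $Q\subset\Gamma$ and uniformly random $x\in X_n$, the total variation distance between the laws of $\{\gamma\in Q\mid f_n(\gamma)x=x\}$ and $\{\gamma\in Q\mid f'_n(\gamma)x=x\}$ tends to $0$.
\end{enumerate}
The group $\Gamma$ is \emph{stable} if every almost action has a strict correction, and \emph{BS-rigid} if every locally genuine one does. Allowing arbitrary corrections defines \emph{UB-flexibly stable} (also called very flexibly stable) and \emph{UB-flexibly BS-rigid} groups.
\end{definition}

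A finite system is testable if and only if its group is BS-rigid \cite[\S1]{BLM2}. UB-flexible BS-rigidity is implied by each of the other three properties, and by the intermediate flexible notions. It passes to finite-index subgroups \cite[\S1.2]{BLM2}.

Recall that a group is \emph{large} if a finite-index subgroup maps onto a non-abelian free group. Agol's RFRS condition is recalled in Section~\ref{sec:setup}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finitely generated group that is large and virtually RFRS. If $b_1^{(2)}(\Gamma)=0$, then $\Gamma$ is not UB-flexibly BS-rigid.
\end{theorem}

Call a finitely generated group \emph{virtually special} if it has a finite-index subgroup that embeds in a right-angled Artin group. In this class we obtain a complete answer when $b_1^{(2)}$ vanishes.

\begin{theorem}\label{thm:special}
For a virtually special group $\Gamma$ with $b_1^{(2)}(\Gamma)=0$, the following are equivalent.
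\begin{enumerate}
\item $\Gamma$ is virtually abelian.
\item $\Gamma$ is stable.
\item $\Gamma$ is UB-flexibly stable.
\item $\Gamma$ is BS-rigid.
\item $\Gamma$ is UB-flexibly BS-rigid.
\end{enumerate}
\end{theorem}
\begin{proof}
Virtually polycyclic groups are stable \cite{BLT}, so (1) implies the other conditions, and each of them implies (5). A virtually special group is virtually RFRS \cite{Ag1}. It is either virtually abelian or large \cite{AM}. Thus (5) implies (1) by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Earlier work}
Finitely generated amenable groups are BS-rigid \cite{BLM1}, virtually free groups are stable \cite{LL}, and surface groups are flexibly stable \cite{LLM}. On the negative side, a group with property $(\tau)$ and infinitely many finite quotients is not BS-rigid \cite{BL,BLM1}. Ioana \cite{Io} proved that $\Sigma\times\Sigma'$ is not UB-flexibly stable when $\Sigma,\Sigma'$ are finitely generated, $\Sigma$ is large and $\Sigma'$ lacks property $(\tau)$. Further examples come from finite-index overgroups and from extensions with finitely generated kernel \cite{BL,BLM2}, including the Rips construction.

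These methods do not reach a closed hyperbolic $3$-manifold group. Such a group lacks property $(\tau)$ and contains no product of infinite groups, and its quotients by non-trivial finitely generated normal subgroups are virtually cyclic. The closest predecessor of Theorem~\ref{thm:main} is Ioana's theorem for $F_2\times\Z$, and our almost actions are a variant of his. His proof that they have no correction uses the exact commutation of the two factors. Most of this paper is devoted to replacing that step.

\subsection{Examples}
Theorem~\ref{thm:special} shows that the flexible stability of surface groups does not survive in dimension three.

\begin{prop}
The following groups are not UB-flexibly BS-rigid. In particular, they are not stable and their finite presentations are not testable.
\begin{enumerate}
\item Fundamental groups of finite-volume hyperbolic $3$-manifolds.
\item Groups of non-trivial knots in $S^3$.
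\item Hyperbolic groups of the form $F_n\rtimes\Z$ with $n\ge2$.
\item Cocompact arithmetic lattices of simplest type in $\mathrm{SO}(n,1)$ with $n\ge3$.
\end{enumerate}
\end{prop}
\begin{proof}
None of these groups is virtually abelian, and all have $b_1^{(2)}=0$ \cite{Lu}. For (1) and (2), virtual specialness is due to Agol, Wise, Liu and Przytycki--Wise; see \cite{AFW}. For (3) it follows from \cite{HW,Ag2}, and for (4) from \cite{BHW}.
\end{proof}

\begin{prop}\label{prop:random}
\leavevmode
\begin{enumerate}
\item A torsion-free, virtually compact special group generated by two elements is not UB-flexibly BS-rigid, unless it is free or virtually abelian.
\item Fix $r\ge1$. Choose $r$ cyclically reduced words of length $\ell$ in two letters, uniformly and independently. The resulting system is not testable, with probability tending to $1$ as $\ell\to\infty$. The same holds in the density model on two generators at every density in $(0,1/6)$.
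\end{enumerate}
\end{prop}
\begin{proof}
(1) By \cite{Sch}, the group $\Gamma$ satisfies the Atiyah conjecture. So $\Q\Gamma$ embeds in a skew field $D$ with $b_1^{(2)}(\Gamma)=\dim_DH_1(\Gamma;D)$. A two-generator presentation computes this homology from a complex $\bigoplus D\to D^2\to D$ whose last map is onto. Since $\Gamma$ is not free, its relation module is non-zero, so the first map is non-zero. Hence $b_1^{(2)}(\Gamma)=0$, and Theorem~\ref{thm:special} applies.

(2) With probability tending to $1$, the group is torsion-free and non-elementary hyperbolic \cite{Ol}. It is cocompactly cubulated \cite{Wi,OW}, and hence virtually compact special \cite{Ag2}. It is not free, because $F_2$ is Hopfian.
\end{proof}

For more unknowns, the argument in (2) applies whenever $b_1^{(2)}$ vanishes. See \cite{DS} for this invariant in the few-relator model.

\subsection{The method}
By Kielak's fibring theorem, we may assume that $\Gamma=G\rtimes\langle u\rangle$ with $G$ finitely generated. Take a map $\psi$ between two $\Gamma$-sets that is almost $G$-equivariant, and follow the defects of $u^h\psi$ as $h$ grows. In a direct product the defects stay in place. In general they spread, according to a linear equation over $\Q\Gamma$.

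We construct graphs on which every solution of this equation, with coefficients in a skew field, must branch heavily. The construction is modelled on expander codes \cite{SS}. A second theorem of Kielak transfers the conclusion to permutations: the set of defects either stays small or grows exponentially. For a correction of our almost action it can grow only linearly, so it stays small forever. This turns out to be impossible.

\section{Suggestions for further research}

Our method needs the equation for the defects to be a square system, and it says nothing when $b_1^{(2)}>0$.

\begin{problem}
Is a random equation in three or more unknowns testable?
\end{problem}

The almost actions below factor through a group $F\times\Z$ with $F$ free, so they are usually not sofic approximations of $\Gamma$.

\begin{problem}
Does every sofic approximation of a closed hyperbolic $3$-manifold group have a correction?
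\end{problem}

\section{BS-rigidity and linear systems on graphs}\label{sec:setup}

Here we set up the notation and state the two propositions on which Theorem~\ref{thm:main} rests.

\subsection{Skew fields and Novikov rings}
A group is \emph{RFRS} if it has a descending chain of finite-index normal subgroups $\Gamma_i$, starting with the whole group and having trivial intersection, such that $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(\Gamma_i;\Q)$. This property passes to subgroups.

Let $\Gamma$ be finitely generated and RFRS. Then $\Q\Gamma$ embeds in the Linnell skew field $D=D(\Gamma)$, and each subgroup $H$ generates a subfield $D(H)$. We use two standard facts; see \cite{Ki} and \cite[Ch.~10]{Lu}.
\begin{itemize}
\item[(D1)] If $[\Gamma:H]=n<\infty$, a transversal is a basis of $D$ over $D(H)$. Left multiplication gives an embedding $\iota_H\colon D\to M_n(D(H))$ that maps $\Q\Gamma$ into $M_n(\Q H)$.
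\item[(D2)] If $\omega\colon H\to\Z$ has kernel $N$ and $\omega(v)=1$, then $D(H)$ is the Ore field of fractions of the skew Laurent polynomial ring $D(N)[v^{\pm1}]$. In particular, it embeds in the skew Laurent series field $D(N)((v))$.
\end{itemize}

For a homomorphism $\omega\colon H\to\mathbb R$, the \emph{Novikov ring} $\cN(H,\omega)$ consists of the formal $\Q$-linear combinations of elements of $H$ whose support meets each set $\{\omega\le t\}$ in a finite set. In the situation of (D2), it is a subring of $D(N)((v))$.

\begin{theorem}[Kielak {\cite[Thms.~5.3 and~5.2]{Ki}}]\label{thm:kielak}
Let $\Gamma$ be an infinite, finitely generated RFRS group.
\begin{enumerate}
\item If $b_1^{(2)}(\Gamma)=0$, then a finite-index subgroup maps onto $\Z$ with finitely generated kernel.
\item Let $A$ be a square matrix over $\Q\Gamma$ that is invertible over $D$. There are a finite-index subgroup $H$ and an open set $\mathcal U\subseteq H^1(H;\mathbb R)$, whose closure contains $H^1(\Gamma;\mathbb R)$, such that $\iota_H(A)$ is invertible over $\cN(H,\omega)$ for all $\omega\in\mathcal U$.
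\end{enumerate}
\end{theorem}
Part (2) is the case of Kielak's Theorem~5.2 in which the chain complex has two terms.

\subsection{The linear system}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. We may replace it by a finite-index subgroup. So assume that $\Gamma$ is RFRS, that $\pi\colon\Gamma\to F$ is onto a non-abelian free group, and that $\chi\colon\Gamma\to\Z$ is onto with kernel $G=\langle g_1,\dots,g_m\rangle$.

The subgroup $\pi(G)$ is non-trivial, normal and finitely generated, so it has finite index in $F$. Replacing $\Gamma$ by its preimage and rescaling $\chi$, we may assume that $\pi(G)=F$. We can then choose $u\in\Gamma$ with
\[
\chi(u)=1,\qquad \pi(u)=1.
\]
Write $u^{-1}g_iu-1=\sum_jJ_{ij}(g_j-1)$ with $J_{ij}\in\Z G$, and put $M=uJ$. If $\varphi$ is a $u$-fixed vector in a $\Q\Gamma$-module, then
\begin{equation}\label{eq:fox}
\xi=\big((g_i-1)\varphi\big)_{i=1}^m\quad\text{satisfies}\quad \xi=M\xi .
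\end{equation}

Write $M=\sum_{f\in F}M_f$, where the entries of $M_f$ are supported on $\pi^{-1}(f)$. Let $S$ consist of a basis of $F$ and its inverses, and fix $L\ge1$ with $M_f=0$ for $|f|>L$. For a function $\xi$ from an $F$-set to $V^m$, where $V$ is a $\Q\Gamma$-module, the equation $\xi=M\xi$ reads
\begin{equation}\label{eq:system}
\xi(x)=\sum_{f\in F}M_f\,\xi(f^{-1}x).
\end{equation}

\subsection{Gadgets and admissible graphs}
We view an $F$-set as a graph with an edge labelled $s$ from $y$ to $sy$ for each $s\in S$. Its reverse is the edge labelled $s^{-1}$ from $sy$ to $y$.

Fix $k=102$ and let $\Delta=\langle\tau_1,\dots,\tau_k\mid\tau_i^2=1\rangle$. The words of even length form a free subgroup $\Lambda$ with basis $t_i=\tau_k\tau_i$, $1\le i<k$. A $\Delta$-set $\cZ$ is a $k$-regular graph. For $B\subseteq\cZ$, let $N_r(B)$ be the $r$-neighbourhood of $B$, and put
\[
\Theta(B)=\{z\in\cZ\mid \tau_iz\in B\text{ for at least }k/2\text{ indices }i\}.
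\]

\begin{definition}
A finite $\Delta$-set $\cZ$ is \emph{admissible} if $|\Theta(B)|\le|B|/2$ whenever $|B|\le|\cZ|/2k$. A finite $\Lambda$-set $X$ is admissible if the induced $\Delta$-set $X^\Delta=X\sqcup\tau_kX$ is admissible.
\end{definition}

\begin{definition}
A \emph{gadget} is a finite $F$-set $\cG$ with $k$ distinct edges $e_1,\dots,e_k$, called \emph{ports}, all labelled by the same letter $a\in S$, such that $\cG$ stays connected when the ports are removed.

For a $\Delta$-set $\cZ$, define an $F$-set $\cZ[\cG]$ on $\cZ\times\cG$ as follows. Take a copy $\{z\}\times\cG$ of $\cG$ for each $z$, and redirect its edge $e_i$ to end at the corresponding vertex of the copy $\{\tau_iz\}\times\cG$.
\end{definition}

Let $\Delta_R$ be the ball of radius $R$ in $\Delta$. For $B\subseteq\cZ$, let $\Supp_R(B)$ be the set of $z\in\cZ$ for which some function $\xi\colon\Delta_{R+L}\times\cG\to D^m$ has the following three properties:
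\begin{itemize}
\item it satisfies \eqref{eq:system}, in the $F$-set $\Delta[\cG]$, at every point of $\Delta_R\times\cG$;
\item it vanishes on $\{\delta\}\times\cG$ whenever $\delta z\notin B$;
\item it does not vanish identically on $\{1\}\times\cG$.
\end{itemize}

\begin{prop}\label{prop:gadget}
There are a gadget $\cG$, an integer $R$ and $c>0$ such that $|\Supp_R(B)|\le|B|/2$ for every admissible $\Delta$-set $\cZ$ and every $B\subseteq\cZ$ with $|B|\le c|\cZ|$.
\end{prop}

\subsection{The growth of defects}
Suppose that a group $H$ acts on a finite set $X$ through a homomorphism $\rho\colon H\to\Lambda$, and also acts on a finite set $Y$. Fix $v\in H$ and a finite set $\cA\subset H$. For a map $\psi\colon X\to Y$, put
\begin{gather*}
\Bad(\psi)=\{x\in X\mid\psi(\rho(g)x)\ne g\psi(x)\text{ for some }g\in\cA\},\\
U(h,h')=\bigcup_{h\le j\le h'}\Bad(v^j\psi).
\end{gather*}
We write $\mu$ for the uniform probability measure on $X$.

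\begin{prop}\label{prop:growth}
There are a finite-index subgroup $H\le\Gamma$, homomorphisms $\rho\colon H\to\Lambda$ and $\omega\colon H\to\Z$, and an element $v\in H$ such that $\rho(v)=1$, $\omega(v)=1$, $[\Lambda:\rho(H)]<\infty$, and the following holds.

Let $\cA\subset\ker\omega$ be a finite symmetric set with $H=\langle\cA,v\rangle$, and let $\eta>0$. Then there are $C\in\mathbb N$ and $c>0$ such that, for every admissible $\Lambda$-set $X$, finite $H$-set $Y$, map $\psi\colon X\to Y$ and integer $h\ge0$ with $\mu(U(-C,h+C))\le c$,
\[
\mu(U(0,h))\le\eta\,\mu(U(0,h+C))+C\mu(U(-C,C)).
\]
\end{prop}

\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:gadget}}
We first rewrite \eqref{eq:system} as an equation for signals travelling along non-backtracking paths. We then build a gadget in which signals must branch.

\subsubsection*{Weights}
A \emph{weighting} of a gadget is an integer-valued function $\wt$ on its edges that changes sign under reversal and vanishes on the ports. Pull it back to $\Delta[\cG]$. Summing along paths gives a cocycle $\wt(f,x)$, and hence a linear action of $F$ on functions,
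\[
(f\cdot\xi)(x)=2^{\wt(f,f^{-1}x)}\xi(f^{-1}x).
\]

\begin{lemma}\label{lem:weights}
The sets $\Supp_R(B)$ do not change if \eqref{eq:system} is replaced by
\begin{equation}\label{eq:weighted}
\xi=\sum_fM_f(f\cdot\xi).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma$ act on $\cG$ through $\pi$, and let $\Gamma'$ be the stabilizer of a vertex $o$. For each $y\in\cG$, choose $\gamma_y\in\Gamma$ with $\gamma_yo=y$. Substitute $\xi(\delta,y)=\gamma_y\zeta(\delta,y)$ in \eqref{eq:system}, and $\xi(\delta,y)=2^{\wt(\gamma_y,o)}\gamma_y\zeta(\delta,y)$ in \eqref{eq:weighted}.

This gives two systems over $\Q\Gamma'$, which differ by the automorphism $\gamma\mapsto2^{\wt(\gamma,o)}\gamma$. By (D2), this automorphism extends to $D(\Gamma')$. Membership in $\Supp_R(B)$ is determined by ranks of matrices over $\Q\Gamma'$, and these can be computed over $D(\Gamma')$.
\end{proof}

\subsubsection*{Signals}
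Let $K=D(G)((u))\supseteq D$, with the absolute value $|\sum_{j\ge j_0}d_ju^j|=e^{-j_0}$ for $d_{j_0}\ne0$. It is complete and ultrametric. Non-zero rationals have absolute value $1$, and the entries of each $M_f$ have absolute value at most $e^{-1}$. Below, vector spaces are finite-dimensional right $K$-spaces with ultrametric norms. Any two norms on such a space are equivalent.

Given a solution $\xi$ of \eqref{eq:weighted}, put $\tilde\xi=(w\cdot\xi)_{|w|<L}$. Give its target space the norm $\max_we^{-|w|/L}\|\tilde\xi_w\|$. For reduced words $sw$ we have
\[
\tilde\xi_{sw}=s\cdot\tilde\xi_w\quad(|sw|<L),\qquad
\tilde\xi_1=M_1\tilde\xi_1+\sum_{|sw|\le L}M_{sw}(s\cdot\tilde\xi_w).
\]
Thus $\tilde\xi=A_1\tilde\xi+\sum_{s\in S}A_s(s\cdot\tilde\xi)$, where all the coefficients have operator norm at most $\kappa=e^{-1/L}<1$. Multiplying by $(1-A_1)^{-1}$, we may assume that $A_1=0$.

The next step is a form of the Ihara--Bass identity; compare \cite{An}. By the contraction mapping theorem, there are operators $T_s$ with $\|T_s\|\le\kappa$ such that
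\[
T_s=(1-T_sT_{s^{-1}})(1+Q)A_s,\qquad\text{where }Q=\sum_{t\in S}(1-T_tT_{t^{-1}})^{-1}T_tT_{t^{-1}}.
\]
Put
\[
\sigma_s=(1-T_sT_{s^{-1}})^{-1}T_s\big(s\cdot\tilde\xi-T_{s^{-1}}\tilde\xi\big).
\]
Then $\sum_s\sigma_s=(1+Q)\tilde\xi-Q\tilde\xi=\tilde\xi$. Moreover,
\[
s\cdot(\tilde\xi-\sigma_{s^{-1}})=(1-T_{s^{-1}}T_s)^{-1}\big(s\cdot\tilde\xi-T_{s^{-1}}\tilde\xi\big).
\]
Hence $\sigma_s=T_s\big(s\cdot\sum_{t\ne s^{-1}}\sigma_t\big)$.

Regard $\sigma_s(x)$ as a \emph{signal} $\sigma(e)$ on the edge $e$ that has label $s(e)=s$ and ends at $x$. We obtain
\begin{equation}\label{eq:signal}
\sigma(e)=2^{\wt(e)}\sum_{e'}T_{s(e),s(e')}\,\sigma(e'),
\end{equation}
where $T_{t,s}=T_t$, and $e'$ runs over the edges that end at the origin of $e$, other than the reverse of $e$. All these computations are local. The signal on an edge depends only on the values of $\xi$ within distance $L+1$ of it.

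A \emph{representation} consists of spaces $E_s$, $s\in S$, and linear maps $T_{t,s}\colon E_s\to E_t$, for $t\ne s^{-1}$, of norm at most $\kappa$. Equation \eqref{eq:signal} makes sense in any representation. Fix a composition series
\[
0=E^0\subset E^1\subset\dots\subset E^q=E
\]
of the representation just constructed, and give its simple factors the induced norms. These data do not depend on the gadget or the weighting.

For a reduced word $w=s_0s_1\cdots s_n$, said to have $n$ \emph{steps}, put $T_w=T_{s_n,s_{n-1}}\cdots T_{s_1,s_0}$. Words are read in the order in which a path traverses its edges.

\begin{lemma}\label{lem:dichotomy}
A simple representation is of one of the following types.
\begin{itemize}
\item \emph{Periodic}: there are finitely many periodic bi-infinite reduced words such that every $w$ with at least one step and $T_w\ne0$ is a subword of one of them.
\item \emph{Branching}: there is $\ell$ such that every non-zero $y\in E_s$ satisfies $T_wy\ne0$ for at least two words $w$ with $\ell$ steps, and every non-zero functional $\phi$ on $E_s$ satisfies $\phi T_w\ne0$ for at least two such words.
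\end{itemize}
\end{lemma}
\begin{proof}
If all the maps are zero, the representation is periodic. Otherwise, by simplicity, the joint kernel of the maps is zero and their images span everything. So a non-zero vector survives along some word of any given length, and so does a non-zero functional.

For a word $w$ with $n$ steps and first letter $s$, let $E_w\subseteq E_s$ be the joint kernel of the other such words. These subspaces are independent. Let $P_n$ be their direct sum, taken over all words with $n$ steps. Then $P_{n+1}\subseteq P_n$, and each $T_{t,s}$ maps $P_{n+1}$ into $P_n$. Hence the $P_n$ stabilize to a subrepresentation.

Suppose that this subrepresentation is everything. Then, for each $n$, at most $\sum_s\dim E_s$ words with $n$ steps have $T_w\ne0$. Every such word extends on both sides to a longer one. Since their number is bounded, the extensions are unique for large $n$. So these words lie in a finite shift-invariant set of bi-infinite words, and the representation is periodic.

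Otherwise $P_\ell=0$ for some $\ell$, which is the branching condition for vectors. The number of non-zero $T_w$ with $n$ steps is then unbounded in $n$. The same argument applied to the dual representation therefore gives the condition for functionals.
\end{proof}

Collect the periodic words of all the periodic factors of $E$. A \emph{periodic line} is a bi-infinite path labelled by one of these words. Fix one $\ell$ that works for all the branching factors.

\subsubsection*{Construction of the gadget}
A \emph{partial graph} is like the graph of a finite weighted $F$-set, except that some edges may be missing. A \emph{slot} is a pair $(y,s)$ such that no edge labelled $s$ leaves $y$. We attach to it a half-edge of weight zero, carrying an incoming signal in $E_{s^{-1}}$ and an outgoing signal in $E_s$.

Since $\kappa<1$, the incoming signals determine a unique solution of \eqref{eq:signal}. The outgoing signals are then given by the \emph{scattering matrix}. Its entries are convergent weighted sums of the maps $T_w$ over non-backtracking paths from slot to slot. Removing the ports of a gadget leaves a partial graph with two slots for each port.

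\begin{lemma}\label{lem:construction}
There is a weighted gadget with the following properties.
\begin{enumerate}
\item No periodic line in $\cG$ passes through two different ports.
\item For every branching factor and every $I\subset\{1,\dots,k\}$ with $|I|=k/2-1$, the block of the scattering matrix from the ports in $I$ to the ports outside $I$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a partial graph with $2k$ \emph{marked} slots, which will become the ports. We maintain the following condition for every branching factor.
\begin{quote}
$(*)$ The scattering matrix is injective from the marked slots to the unmarked slots, and surjective from the unmarked slots to the marked slots.
\end{quote}

Two operations are used. The first is \emph{growing}: attach a full tree of some depth at each unmarked slot. This does not change the scattering between marked slots. If $(*)$ holds and the depth exceeds $2\ell$, then branching shows that afterwards $(*)$ holds even when any two unmarked slots are ignored.

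The second is \emph{joining} two unmarked slots by an arc labelled by a reduced word $w$. This changes the scattering between the remaining old slots by $O(\kappa^{|w|})$. Ranks do not drop under small perturbations. So if we grow and then join by a sufficiently long arc, $(*)$ persists and no block between marked slots loses rank.

\emph{Step 1: the periodic lines.} In the Cayley tree of $F$, take the ball of radius $n$ around an edge $e$ labelled $a$. Remove $e$ and mark the two resulting slots. Finitely many periodic lines pass through $e$; ignoring orientation, let $r$ be their number. Two of them that share a ray coincide, so for large $n$ they leave the ball through $2r$ distinct slots.

A non-zero input at the marked slots reaches at least $2^{\lfloor n/\ell\rfloor}$ slots, and the dual statement holds for functionals. So for large $n$, condition $(*)$ holds even when those $2r$ slots are ignored. Join the two exit slots of each line by a long arc that continues its label. Choose the length so that, with $e$ restored, the line closes up after a multiple of its period.

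Take $k$ disjoint copies of the result. Condition $(*)$ holds. Every periodic line through the $i$-th port stays in the $i$-th copy, whatever edges are added later. This gives (1). By growing and joining, make the partial graph connected.

\emph{Step 2: increasing a rank.} Suppose that one of the blocks $\mathsf S$ in (2) is not injective. Its target has larger dimension than its source. So there are a non-zero vector $y$ and a non-zero functional $\phi$ with $\mathsf Sy=0$ and $\phi\mathsf S=0$.

After growing, we can choose distinct unmarked slots $p,p'$ such that $y$ produces an outgoing signal $y_p\ne0$ at $p$, and $\phi$ pulls back to a functional $\phi_{p'}\ne0$ on the incoming signals at $p'$. Define $y_{p'}$ and $\phi_p$ in the same way; they may be zero.

Let $m_n$ be the maximum of $\|T_w\|$ over words with $n$ steps, so $0<m_n\le\kappa^n$. By simplicity, the images of $y_p$ under finitely many maps $T_w$ span every $E_s$, and the dual statement holds for $\phi_{p'}$. Add a suitable prefix and suffix, taken from these finite lists, to a word attaining $m_n$. We get a word $w$ with at least $n$ steps that can label an arc from $p$ to $p'$ and satisfies
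\[
|\phi_{p'}T_wy_p|\ge c_0m_n,
\]
where $c_0>0$ does not depend on $n$. Also $\|T_w\|,\|T_{w^{-1}}\|\le m_n$.

Add this arc, giving one of its edges weight $j\in\{0,1\}$ and the others weight zero. Let $\mathsf S_j$ be the new block. Sorting paths by the number of times they traverse the arc gives $\|\mathsf S_j-\mathsf S\|=O(m_n)$ and
\[
\phi\mathsf S_jy=2^j\phi_{p'}T_wy_p+2^{-j}\phi_pT_{w^{-1}}y_{p'}+O(m_n^2).
\]
In particular,
\[
\tfrac23\,\phi\mathsf S_1y-\tfrac13\,\phi\mathsf S_0y=\phi_{p'}T_wy_p+O(m_n^2).
\]
Hence, for large $n$, one choice of $j$ gives $|\phi\mathsf S_jy|\ge c_0m_n$.

If $\mathsf S_j$ had the same rank as $\mathsf S$, the Schur complement formula would give $|\phi\mathsf S_jy|=O(\|\mathsf S_j-\mathsf S\|^2)=O(m_n^2)$. So for large $n$ this rank increases, while $(*)$ persists and no other rank drops. After finitely many repetitions, (2) holds.

\emph{Step 3: closing up.} Grow to a large depth. For each $s$, there are equally many unmarked slots with labels $s$ and $s^{-1}$. Pair them arbitrarily by edges of weight zero. Every new path between marked slots is long, so (2) persists. Finally, restore the ports.
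\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
Use the gadget of Lemma~\ref{lem:construction}. Let $z\in\Supp_R(B)$. By Lemma~\ref{lem:weights}, this is witnessed by a local solution $\xi$ of \eqref{eq:weighted}. Extend $\xi$ by zero and let $\sigma$ be the associated signal.

Let $W_j\subseteq\Delta$ be the set of $\delta$ such that $\sigma(e)\notin E^{j-1}$ for some edge $e$ meeting the copy $\{\delta\}\times\cG$. Then $W_{q+1}=\emptyset$. Also $1\in W_1$, because $\tilde\xi=\sum_s\sigma_s$. We claim that
\begin{equation}\label{eq:core}
W_j\cap\Delta_{R-L-4}\subseteq\Theta(W_j)\cup N_1(W_{j+1}).
\end{equation}

Take $\delta$ in the left-hand side, with $\delta\notin N_1(W_{j+1})$. On the copy at $\delta$ and on its neighbours, $\sigma$ defines a solution of \eqref{eq:signal} in the simple factor $E^j/E^{j-1}$. This solution is non-zero on some edge $e$ meeting the copy at $\delta$.

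Suppose that the factor is periodic. By Lemma~\ref{lem:construction}(1), every periodic line through $e$ stays in the copy at $\delta$ and at most one of its neighbours. Iterate \eqref{eq:signal} $n$ times. Only these lines contribute, and they contain finitely many edges. So the signal on $e$ is $O(\kappa^n)$ for every $n$, a contradiction.

Hence the factor is branching. The incoming signals at the ports of this copy are not all zero, since they determine the rest. By Lemma~\ref{lem:construction}(2), at least $k/2$ ports carry a non-zero incoming or outgoing signal. For each such port $i$ we have $\tau_i\delta\in W_j$. This proves \eqref{eq:core}.

Now define subsets of $\cZ$, for $1\le j\le q$, by
\[
B_j^0=N_{L+2}(B),\qquad B_j^{r+1}=\Theta(B_j^r)\cup N_1(B_{j+1}^r),\qquad B^r_{q+1}=\emptyset .
\]
By \eqref{eq:core} and induction on $r$, we have $\delta z\in B_j^r$ for all $\delta\in W_j\cap\Delta_{R-L-4-r}$. Thus $\Supp_R(B)\subseteq B_1^r$ when $R\ge L+4+r$.

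As long as these sets have size at most $|\cZ|/2k$, admissibility gives
\[
|B_j^{r+1}|\le\tfrac12|B_j^r|+(k+1)|B_{j+1}^r|.
\]
This triangular recursion yields $|B_j^r|\le C(r+1)^q2^{-r}|B|$, with $C$ depending only on $k,q,L$. Choose $c$ so small that this bound is at most $|\cZ|/2k$ for all $r$. Then choose $r$ so that it is at most $|B|/2$, and put $R=L+4+r$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}
Fix $\cG$ and $R$ from Proposition~\ref{prop:gadget}, and a vertex $o\in\cG$. Let $\Gamma$ act on $F$-sets through $\pi$. The elements of $\Gamma$ that send $(1,o)\in\Delta[\cG]$ into $\Lambda\times\{o\}$ form a finite-index subgroup $\Gamma_1$.

The formula $\gamma(1,o)=(\rho(\gamma),o)$ defines a homomorphism $\rho\colon\Gamma_1\to\Lambda$. It is onto because $\Delta[\cG]$ is connected. In every $\cZ[\cG]$ we have $\gamma(z,o)=(\rho(\gamma)z,o)$ for $\gamma\in\Gamma_1$. Also $u\in\ker\rho$.

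\subsubsection*{Passing to a Novikov ring}
For $B'\subseteq\Delta_{R+L}$, consider the following linear system on functions $\xi$ on $\Delta_{R+L}\times\cG$. It consists of the equations \eqref{eq:system} on $\Delta_R\times\cG$, together with the equations $\xi(\delta,y)=0$ for $\delta\notin B'$. Let $\mathbf A$ be its matrix, whose entries lie in $\Q\Gamma$.

Suppose that every solution over $D$ vanishes on $\{1\}\times\cG$. Then each coordinate of $\xi$ on that copy, viewed as a row vector $\mathbf b$, lies in the row space of $\mathbf A$ over $D$. Choose a maximal invertible square submatrix $\mathbf A_0$. Let $\mathbf A_1$ consist of the corresponding rows of $\mathbf A$, and let $\mathbf b_0$ be the restriction of $\mathbf b$ to the corresponding columns. Then
\begin{equation}\label{eq:rule}
\mathbf b=\mathbf b_0\mathbf A_0^{-1}\mathbf A_1.
\end{equation}

There are finitely many such identities. Apply Theorem~\ref{thm:kielak}(2) to the block sum of all the matrices $\mathbf A_0$, obtaining $H_0$ and $\mathcal U$. Choose a rational $\omega\in\mathcal U$ so close to $\chi|_{H_0}$ that
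\begin{equation}\label{eq:positive}
\omega(\gamma^{-1}u^j\gamma)>0\qquad\text{whenever }\gamma\in\Gamma,\ j>0\text{ and }\gamma^{-1}u^j\gamma\in H_0.
\end{equation}
This amounts to finitely many open conditions, all satisfied by $\chi$.

Choose a positive power $v$ of $u$ in $H_0$, and put $H=(\ker\omega\cap\Gamma_1)\langle v\rangle$. This subgroup has finite index. Restrict $\rho$ and $\omega$ to $H$, and rescale $\omega$ so that $\omega(v)=1$.

Write $\cN=\cN(H,\omega)$. The ring $\cN(H_0,\omega)$ is free over $\cN$ on a transversal, so each $\iota_H(\mathbf A_0)$ is invertible over $\cN$. By (D2), both $\cN$ and $D(H)$ lie in one skew field, where the inverse is unique. Therefore, after applying $\iota_H$, all the identities \eqref{eq:rule} hold over $\cN$.

\subsubsection*{Defects as a solution of the linear system}
Fix $\cA$, and let $X,Y,\psi$ be as in the proposition. In the rest of this subsection, $C$ denotes constants that may change from line to line and do not depend on $X,Y,\psi,h$ or $\eta$.

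Fix a transversal for $\Gamma/H$ containing $1$, and let $H$ act on $\Z$ by translation through $\omega$. Consider the $\Gamma$-sets
\[
\widetilde X=\Gamma\times_H(X\times\Z),\qquad \widetilde Y=\Gamma\times_HY,\qquad \Omega=\Gamma\times_H(\Z\times Y).
\]
We write their points with first coordinate in the transversal, and call the $\Z$-coordinate the \emph{height}.

There is an equivariant map $\widetilde X\to X^\Delta[\cG]$ given by $[\gamma,x,h]\mapsto\gamma(x,o)$. Call the $X^\Delta$-coordinate of the image the \emph{shadow} of $[\gamma,x,h]$. It lies within bounded distance of $x$. A fixed element of $\Gamma$ changes heights and shadows by bounded amounts, and $u$ preserves shadows.

Define $\Psi^0\colon\widetilde X\to\widetilde Y$ by $\Psi^0[\gamma,x,h]=[\gamma,v^h\psi(x)]$. Let $\gamma'$ be one of $u^{\pm1},g_1^{\pm1},\dots,g_m^{\pm1}$. Rewriting in terms of $\cA$ and $v$ shows that $\Psi^0$ is $\gamma'$-equivariant at a point of height $h$, unless the shadow of that point lies in $N_C(U(h-C,h+C))$.

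By \eqref{eq:positive}, $\langle u\rangle$ acts freely on $\Gamma\times_H\Z$ with finitely many orbits. Along each orbit, the height is a linear function of positive slope, up to a bounded error. Choose orbit representatives, including $[1,0]$. Let $\Psi\colon\widetilde X\to\widetilde Y$ be the $u$-equivariant map that agrees with $\Psi^0$ over these representatives. Since $\rho(v)=1$, we have $\Psi=\Psi^0$ at all points $[1,x,h]$.

Call $\tilde x\in\widetilde X$ \emph{defective} if $\Psi(g_i^{-1}\tilde x)\ne g_i^{-1}\Psi(\tilde x)$ for some $i$. Let $B(h,h')\subseteq X^\Delta$ be the set of shadows of the defective points with height in $[h,h']$. For $h\le0\le h'$, we claim that
\begin{equation}\label{eq:compare}
B(h,h')\subseteq N_C\big(U(h-C,h'+C)\big),\qquad U(0,h')\subseteq N_C\big(B(-C,h'+C)\big).
\end{equation}
For the first inclusion, note that $\Psi$ can differ from $\Psi^0$ at $\tilde x$ only if $\Psi^0$ fails to be $u$-equivariant somewhere on the orbit segment from the representative to $\tilde x$. All points of this segment have the same shadow. For the second, write the elements of $\cA$ as words in $u,g_1,\dots,g_m$, and use that $\Psi=\Psi^0$ at the points $[1,x,h]$.

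The graph of $\Psi$ is a subset of $\Gamma\times_H(X\times\Z\times Y)$, which embeds equivariantly in $X^\Delta[\cG]\times\Omega$. Let $\varphi$ be the indicator function of the graph. It is $u$-invariant, so by \eqref{eq:fox} the vector $\xi=((g_i-1)\varphi)_i$ satisfies $\xi=M\xi$. The set $B(h,h')$ consists exactly of those $z\in X^\Delta$ over which $\xi$ has a non-zero value at some height in $[h,h']$.

Let $V$ be the space of $\Q$-valued functions on $\Omega$ whose support is bounded below in height. It is induced from the $\cN$-module of such functions on $\Z\times Y$. So $M_{[\Gamma:H]}(\cN)$ acts on $V$, extending the action of $\Q\Gamma$ through $\iota_H$. Each fixed matrix lowers the minimal height of a support by at most a constant, which does not depend on $Y$.

Let $\xi^+$ be obtained from $\xi$ by setting all values at negative heights to zero. We view it as a function $X^\Delta[\cG]\to V^m$. It satisfies \eqref{eq:system} on every copy of $\cG$ outside $N_C(B(-C,C))$.

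\subsubsection*{The inequality}
Let $C_0$ bound the loss of height caused by the finitely many coefficients $\iota_H(\mathbf b_0\mathbf A_0^{-1})$. Fix $h\ge0$, put $B=B(0,h+C_0)$, and suppose that
\[
z\notin\Supp_R(B)\cup N_{R+C}(B(-C,C)).
\]
Pull $\xi^+$ back to $\Delta[\cG]$ along $\delta\mapsto\delta z$. Apply the identities \eqref{eq:rule} for the set $B'=\{\delta\in\Delta_{R+L}\mid\delta z\in B\}$.

The rows coming from \eqref{eq:system} contribute zero. Hence the values of $\xi^+$ over $z$ are combinations of its values over points outside $B$. The latter are supported at heights greater than $h+C_0$. So $z\notin B(0,h)$.

By Proposition~\ref{prop:gadget}, we conclude that
\[
|B(0,h)|\le\tfrac12|B(0,h+C_0)|+C|B(-C,C)|,
\]
provided that $|B(0,h+C_0)|/|X|$ is below a fixed positive constant. Iterate this $r$ times and use \eqref{eq:compare} at both ends. We obtain
\[
|U(0,h)|\le C2^{-r}|U(0,h+rC_0+C)|+C|U(-C,C)|,
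\]
provided that $\mu(U(-C,h+rC_0+C))$ is below a fixed positive constant. Choose $r$ with $C2^{-r}\le\eta$, and enlarge the constants to get the stated form. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Take $H,\rho,\omega,v$ from Proposition~\ref{prop:growth}. It suffices to construct a locally genuine almost action of $H$ that has no correction. Fix $n\ge1$ with $t_1^n\in\rho(H)$.

\subsubsection*{The almost action}
Let $p$ run over the large primes congruent to $1$ modulo $404$, and let $X=\mathrm{PSL}_2(\mathbb F_p)$. By \cite{LPS}, $X$ has a symmetric generating set $b_1,\dots,b_k$ whose Cayley graph has girth tending to infinity, and all of whose eigenvalues other than $k$ have absolute value at most $2\sqrt{101}<21$.

Let $t_i$ act on $X$ as left multiplication by $b_k^{-1}b_i$. Write $\lambda^0$ for the resulting action of $\lambda\in\Lambda$. Then $X^\Delta$ is the bipartite double of the Cayley graph. By the expander mixing lemma, for $B,B'\subseteq X^\Delta$ with $|B|\le|X^\Delta|/2k$,
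\begin{equation}\label{eq:mixing}
\#\{(z,i)\mid z\in B',\ \tau_iz\in B\}\le|B'|+21\sqrt{|B||B'|}.
\end{equation}

Let $\theta$ be right multiplication by an element of order $p$. It commutes with every $\lambda^0$, and all its cycles have length $p$. In each cycle choose an interval of length $\lfloor p/2n\rfloor$, and let $P$ be the union of these intervals. Let $\alpha$ be the permutation that fixes $X\setminus P$ and rotates each interval, so that $\alpha=\theta$ on each interval except at its last point.

From now on, $\Lambda$ acts on $X$ by the \emph{twisted} action, in which $t_1$ acts as $t_1^0\alpha$ and the other $t_i$ act as before.

This $\Lambda$-set is admissible. Indeed, only $\tau_1$ has changed. So for $|B|\le|X^\Delta|/2k$ and $B'=\Theta(B)$, inequality \eqref{eq:mixing} gives $50|B'|\le|B'|+21\sqrt{|B||B'|}$. Hence $|B'|\le|B|/2$.

Fix $\lambda\in\Lambda$. Induction on its length shows that, outside a set of measure $O(1/p)$,
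\begin{equation}\label{eq:twist}
\lambda x=\theta^{j_\lambda(x)}\lambda^0x,\qquad |j_\lambda(x)|\le|\lambda|,\qquad j_\lambda(\theta x)=j_\lambda(x).
\end{equation}
The excluded points are those whose path passes near an endpoint of an interval. It follows that
\[
f_p(\gamma)=\theta^{\omega(\gamma)}\rho(\gamma)
\]
is an almost action of $H$.

This almost action is locally genuine, as witnessed by the homomorphisms $f'_p(\gamma)=\theta^{\omega(\gamma)}\rho(\gamma)^0$. If $\rho(\gamma)=1$, then $f_p(\gamma)=f_p'(\gamma)$. If $\lambda=\rho(\gamma)\ne1$, then for large $p$ the girth bound shows that $\lambda^0$ is left multiplication by a non-trivial element. The proportion of fixed points of any $\theta^j\lambda^0$ is at most the reciprocal of the size of the conjugacy class of that element, which tends to $0$. By \eqref{eq:twist}, both $f_p(\gamma)$ and $f_p'(\gamma)$ therefore fix $o(|X|)$ points.

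Although $\theta$ almost commutes with the twisted action, some of its powers do not. For $\lambda=t_1^n$ we may take
\[
j_\lambda(x)=\#\{0\le i<n\mid(t_1^0)^ix\in P\}.
\]
This function is positive on $P$. It vanishes on at least half of each $\theta$-cycle, since $t_1^0$ permutes these cycles. Outside the excluded sets, $\theta^h\lambda x\ne\lambda\theta^hx$ whenever $j_\lambda(x)\ne j_\lambda(\theta^hx)$. Averaging over $0\le h<p$ gives
\begin{equation}\label{eq:noncommute}
\max_{h\ge0}d(\theta^ht_1^n,\,t_1^n\theta^h)\ge\frac1{4n}-o(1).
\end{equation}

\subsubsection*{Expansion of the untwisted part}
Let $\Lambda_0=\langle t_2,\dots,t_{k-1}\rangle$. It commutes exactly with $\theta$. Applying \eqref{eq:mixing} to $\tau_kB$ and $B$ gives
\[
\sum_{i=2}^{k-1}|t_iB\setminus B|\ge(100-22)|B|\ge|B|\qquad\text{for }B\subseteq X\text{ with }\mu(B)\le1/k.
\]
Let $\lambda_1,\dots,\lambda_r$ be a transversal for $\Lambda_0\cap\rho(H)$ in $\Lambda_0$. Write $t_i\lambda_j=\lambda_{j'}\lambda_{ij}$ with $\lambda_{ij}\in\Lambda_0\cap\rho(H)$. Applying the last inequality to $\bigcup_j\lambda_jB$ gives
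\begin{equation}\label{eq:expansion}
\mu(B)\le\sum_{i,j}\mu(\lambda_{ij}B\setminus B)\qquad\text{whenever }\mu(B)\le c_0:=1/kr.
\end{equation}

Since $\rho(v)=1$, we have $\rho(\ker\omega)=\rho(H)$. Choose a finite symmetric set $\cA\subset\ker\omega$ such that $H=\langle\cA,v\rangle$ and $\rho(\cA)$ contains all the $\lambda_{ij}$.

\subsubsection*{There is no correction}
Suppose that $f_p$ has a correction $Y\supseteq X$, and let $\psi\colon X\to Y$ be the inclusion. Let $Z$ be the set of $x\in X$ for which at least one of the equalities
\[
vx=\theta x,\qquad gx=\rho(g)x,\qquad\theta\rho(g)x=\rho(g)\theta x\qquad(g\in\cA)
\]
fails. Here $vx$ and $gx$ refer to the action on $Y$. Then $\eps=\mu(Z)$ tends to $0$ as $p\to\infty$. All constants below are independent of $p$.

For $h\ge0$, put $a_h=\mu(U(0,h))$ and
\begin{align*}
E_h&=\{x\mid v^hx\ne\theta^hx\},\\
K_h&=\{x\mid\theta^h\rho(g)x\ne\rho(g)\theta^hx\text{ for some }g\in\cA\}.
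\end{align*}
We record three consequences of the definitions.
\begin{enumerate}
\item[(a)] $E_{h+1}\subseteq E_h\cup\theta^{-h}Z$ and $K_{h+1}\subseteq K_h\cup\theta^{-h}Z$.
\item[(b)] Outside $\theta^{-h}Z\cup E_h\cup\rho(\cA)E_h$, the sets $\Bad(v^h\psi)$ and $K_h$ coincide.
\item[(c)] If $x\notin\theta^{-h}Z\cup E_h\cup\Bad(v^h\psi)$, then $\lambda_{ij}x\notin E_h$ for all $i,j$.
\end{enumerate}
For (c), take $g\in\cA$ with $\rho(g)=\lambda_{ij}$. Then
\[
v^h(\lambda_{ij}x)=gv^hx=g\theta^hx=\lambda_{ij}\theta^hx=\theta^h\lambda_{ij}x.
\]

Assume that $\mu(E_h)\le c_0$. By (c) and \eqref{eq:expansion}, and then by (b),
\begin{equation}\label{eq:self}
\mu(E_h)+\mu(K_h)\le C_1(a_h+\eps).
\end{equation}
Applying (a) and (b) at the times $h,\dots,h+j$, we deduce that
\begin{equation}\label{eq:linear}
a_{h+j}\le C_2\big(a_h+(j+1)\eps\big)\qquad\text{for all }j\ge0,
\end{equation}
where $C_2$ does not depend on $h$ or $j$.

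Apply Proposition~\ref{prop:growth} with $\eta=1/(2C_2)$, obtaining $C$ and $c$. For $|j|\le C$, the maps $v^j\psi$ and $\theta^j$ agree outside a set of measure at most $C\eps$. Hence $\mu(U(-C,C))\le C_3\eps$ for some constant $C_3$. Put $A=C+2+2CC_3$. We claim that, for large $p$ and all $h\ge0$,
\[
a_h\le A\eps\qquad\text{and}\qquad\mu(E_h)\le c_0.
\]

This holds for $h=0$. Suppose that it holds for $h$. By \eqref{eq:linear},
\[
a_{h+1+C}\le C_2(A+C+2)\eps.
\]
For large $p$, independently of $h$, the smallness hypothesis of Proposition~\ref{prop:growth} is therefore satisfied at $h+1$. So
\[
a_{h+1}\le\tfrac12(A+C+2)\eps+CC_3\eps=A\eps.
\]
By (a) and \eqref{eq:self}, we also have $\mu(E_{h+1})\le C_1(A+1)\eps+\eps\le c_0$ for large $p$. This proves the claim.

Now \eqref{eq:self} gives $\sup_h\mu(K_h)\le C_1(A+1)\eps\to0$. Since $t_1^n$ is a fixed word in $\rho(\cA)$, it follows that
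\[
\sup_{h\ge0}d(\theta^ht_1^n,\,t_1^n\theta^h)\to0.
\]
This contradicts \eqref{eq:noncommute}. Thus $H$ is not UB-flexibly BS-rigid, and neither is $\Gamma$. \qed

\end{document}
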